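\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem*{thD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\hx}{\widehat{x}}
\newcommand{\hf}{\widehat{f}}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\hnu}{\widehat{\nu}}
\newcommand{\hE}{\widehat{E}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\htop}{h_{\mathrm{top}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
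\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\newcommand{\partn}[1]{\smallskip\noindent\textbf{#1.}}

\begin{document}

\title[Entropy, periodic orbits and rigidity]{Entropy, periodic orbits and rigidity for uniformly quasiregular maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish, for uniformly quasiregular maps of closed manifolds, three basic theorems on the iteration of rational maps. No assumption is made on the branch set. We prove that a uniformly quasiregular map of degree $d\ge2$ has topological entropy $\log d$ and a unique measure of maximal entropy. We prove that its repelling periodic points are dense in the Julia set. Finally we prove that in dimension at least three the measure of maximal entropy is absolutely continuous only for Latt\`es maps. Hence, on a manifold of such dimension that is not a rational homology sphere, every uniformly quasiregular map of degree $d\ge 2$ is a Latt\`es map, and the manifold is a finite quotient of a torus. The proofs rest on a principle with a counterpart in one-dimensional dynamics: orbits with bad pull-backs are too few to carry entropy.
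\end{abstract}

\maketitle
\tableofcontents

\section{Introduction. The main results}

Uniformly quasiregular maps are the branched self-coverings of a manifold whose iterates have a common bound on their dilatation. Iwaniec and Martin \cite{IM} constructed such maps on spheres of dimension $n\ge3$. Their iteration theory follows that of rational maps until inverse branches of high iterates are needed. For rational maps these branches are obtained from the finiteness of the critical set. In higher dimension a non-empty branch set is infinite, it can meet the Julia set, and there is no control of its forward orbit. Here we construct inverse branches for an arbitrary uniformly quasiregular map $f$ of degree $d\ge2$ of a closed manifold $M$.

We apply them to three questions.

\medskip
1. We prove that the topological entropy of $f$ is $\log d$, and that exactly one invariant measure has this entropy. This is Theorem A. For rational maps see \cite{Ly}, \cite{FLM} and \cite{Man}.

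\medskip
2. We prove that the Julia set is the closure of the set of repelling periodic points, and that $(1+o(1))d^k$ repelling fixed points of $f^k$ equidistribute. This is Theorem B. For rational maps these are theorems of Fatou and Julia, and of Lyubich \cite{Ly}.

\medskip
3. We prove that for $n\ge3$ only Latt\`es maps have an absolutely continuous ergodic measure of positive entropy. This is Theorem C; compare Zdunik's theorem \cite{Zd}. It classifies the uniformly quasiregular maps of all manifolds other than rational homology spheres.

\medskip
Okuyama and Pankka \cite{OP} constructed a natural invariant measure $\mu_f$. Kangasniemi, Okuyama, Pankka and Sahlsten \cite{KOPS} proved that $\htop(f)\le\log d$, with equality if $M$ is \emph{not} a rational homology sphere. Their lower bound needs $\mu_f$ to vanish on the branch set. They obtain this from Kangasniemi's theorem \cite{K1} that $\mu_f$ is absolutely continuous on those manifolds. This left open the basic case $M=S^n$. As far as we know, uniqueness of the maximal measure was open in general in dimension $n\ge3$.

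Fixed points of uniformly quasiregular maps were classified by Hinkkanen, Martin and Mayer \cite{HMM}. Siebert proved that on the sphere every point of the Julia set is a limit of periodic points. To our knowledge, density of the \emph{repelling} ones was known only under additional assumptions, such as restrictions on the orbit of the branch set. See \cite{Si} and the survey \cite{Be}.

Martin and Mayer \cite{MM} proved that a uniformly quasiregular map of $S^n$, $n\ge3$, is a Latt\`es map if its conical points have positive volume. They conjectured that positive volume of the Julia set is enough. Ha\"{\i}ssinsky and Pilgrim \cite{HP} obtained the Latt\`es property on manifolds under expansion and bounded degree hypotheses. By \cite{K1}, the Julia set has positive volume whenever $M$ is not a rational homology sphere. Corollary~\ref{c:lattes} gives the conjectured conclusion on all these manifolds.

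The statement of our main lemma is modelled on the work of Przytycki and Rivera-Letelier on interval maps \cite{PRL}. They divide pull-backs into good and bad ones, and show that the number of bad ones grows at an arbitrarily small exponential rate, whatever the critical orbits do. A measure of positive entropy must therefore live on good pull-backs; see \cite[Sections 5, 6 and Appendix B]{PRL}. Their count uses that only finitely many pull-backs capture a critical point at each step, which fails in our setting. We count by volume instead. We call a time good if the largest round ball inside the Bowen ball halves soon afterwards. At good times the pull-backs have bounded degree. Orbits with few good times have large Bowen balls, so there are few of them. This is the Key Lemma, Lemma~\ref{key}.

\subsection{Uniformly quasiregular maps and related notions}

Throughout, $M$ is a closed, connected, oriented Riemannian manifold of dimension $n\ge2$. The terms \emph{null}, \emph{singular} and \emph{absolutely continuous} refer to its volume. Invariant measures are Borel probability measures.

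\begin{defi}
A continuous map $g$ from a domain of $\R^n$ or $M$ into $\R^n$ or $M$ is \emph{$K$-quasiregular} if $g\in W^{1,n}_{\rm loc}$ and $\|Dg\|^n\le K\Jac g$ almost everywhere. A map $f:M\to M$ is \emph{uniformly quasiregular} if there is $K$ such that all iterates $f^k$ are $K$-quasiregular.
\end{defi}

We fix a uniformly quasiregular map $f:M\to M$ of degree $d\ge2$. Its \emph{Julia set} $J$ consists of the points in no neighbourhood of which the iterates form a normal family. It is compact and $f^{-1}(J)=J=f(J)$.

A non-constant quasiregular map $g$ is open and discrete, and has a \emph{local index} $i(x,g)\ge1$ at each point. Its \emph{branch set} $\Br(g)=\{x:i(x,g)\ge2\}$ is the set where it is not locally injective. The operator
$$
\sL\varphi(y):=\frac1d\sum_{x\in f^{-1}(y)}i(x,f)\,\varphi(x)
$$
preserves continuous functions, and $\sL1=1$. A probability measure $\nu$ is \emph{balanced} if $\int\sL\varphi\,d\nu=\int\varphi\,d\nu$ for all continuous $\varphi$, and hence for all bounded Borel $\varphi$.

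\begin{theo}[Okuyama and Pankka \cite{OP}]\label{OP}
There is a balanced, invariant, non-atomic and mixing probability measure $\mu=\mu_f$ whose support is $J$. For all $a\in M$ outside a null set,
\begin{equation}\label{e:equi}
\sL^k\varphi(a)\to\int\varphi\,d\mu\quad\text{for every continuous }\varphi .
\end{equation}
\end{theo}

\subsection{Statement of Theorem A: the measure of maximal entropy}

\begin{thA}
Let $f$ be a uniformly quasiregular map of $M$ of degree $d\ge2$. Then
\begin{description}
\item[1. Entropy] $\htop(f)=h_{\mu_f}(f)=\log d$, and $\mu_f(\Br(f))=0$.
\item[2. Uniqueness] Every invariant measure other than $\mu_f$ has entropy strictly less than $\log d$.
\end{description}
\end{thA}

On a rational homology sphere the spectral radius of $f$ on real homology is $d$. So Theorem A supplies the case of Shub's entropy conjecture for these maps that was left open in \cite{KOPS}.

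\subsection{Repelling periodic orbits}

\begin{defi}
A fixed point $p$ of $f^k$ is \emph{repelling} if $f^k$ has a continuous inverse branch $\phi$ on a neighbourhood $B$ of $p$ such that $\phi(p)=p$, $\overline{\phi(B)}\subset B$, and $\phi^m\to p$ uniformly on $B$.
\end{defi}

Repelling points lie in $J$. See \cite{HMM} for their description by generalized derivatives.

\begin{thB}
Let $f$ be as in Theorem A. There are finite sets $Q_k$ of repelling fixed points of $f^k$ such that
$$
\frac1{d^k}\sum_{p\in Q_k}\delta_p\longrightarrow\mu_f\quad\text{weakly}^*,\ \text{as }k\to\infty .
$$
In particular, $J$ is the closure of the set of repelling periodic points.
\end{thB}

\subsection{Latt\`es maps}

\begin{defi}[see \cite{May}, \cite{AKP}]
We call $f$ a \emph{Latt\`es map} if there are a discrete cocompact group $\Gamma$ of orientation preserving isometries of $\R^n$, a quasiregular map $h$ of $\R^n$ onto $M$ whose fibres are the orbits of $\Gamma$, and an expanding linear similarity $T$, such that
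$$
T\Gamma T^{-1}\subset\Gamma\quad\text{and}\quad f\circ h=h\circ T .
$$
\end{defi}

\begin{thC}
Let $f$ be as in Theorem A and let $n\ge3$. The following are equivalent.
\begin{enumerate}
\item $f$ is a Latt\`es map.
\item $\mu_f$ is absolutely continuous.
\item Some ergodic invariant measure of positive entropy is not singular.
\end{enumerate}
\end{thC}

Kangasniemi \cite{K1} proved that (2) holds whenever $M$ is not a rational homology sphere. By Bieberbach's theorem, $\Gamma$ contains a normal lattice of translations of finite index. So we obtain the following.

\begin{coro}\label{c:lattes}
Let $n\ge3$ and suppose that $M$ is not a rational homology sphere. Then every uniformly quasiregular map of $M$ of degree at least $2$ is a Latt\`es map. If such a map exists, its Julia set is $M$, and $M$ is homeomorphic to the quotient of a flat torus by a finite group of isometries.
\end{coro}

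\subsection{Measures of positive entropy}

Let $\widehat M$ be the compact space of backward orbits $\hx=(x_0,x_{-1},\dots)$, where $f(x_{-k-1})=x_{-k}$, and put $\hf(\hx)=(f(x_0),x_0,x_{-1},\dots)$. An invariant measure $\nu$ lifts to a unique $\hf$-invariant measure $\hnu$, which is ergodic or mixing if $\nu$ is. Let $W_k(\hx,r)$ be the component of $f^{-k}(B(x_0,r))$ containing $x_{-k}$.

\begin{defi}
A backward orbit $\hx$ is \emph{$r$-regular} if $f^k$ is injective on $W_k(\hx,r)$ for every $k$, and $\diam W_k(\hx,r)\to0$. It is \emph{regular} if it is $r$-regular for some $r>0$, and hence for all smaller $r$.
\end{defi}

Theorems A and B, and through them Theorem C, rest on the following counterpart of Ledrappier's theorem for rational maps \cite{L2}. It involves no Lyapunov exponents and no integrability condition near $\Br(f)$.

\begin{thD}
Let $f$ be as in Theorem A and let $\nu$ be an ergodic invariant measure with $h_\nu(f)>0$. Then $\nu(J)=1$, $\nu(\Br(f))=0$, and $\hnu$-almost every backward orbit is regular.
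\end{thD}

\subsection{Complementary remarks}

\

1. For $n=2$ the map $f$ is quasiconformally conjugate to a holomorphic one, see \cite{Hi} for the sphere. So Theorems A, B and D are new only for $n\ge3$.

2. Rational homology spheres must be excluded in Corollary~\ref{c:lattes}. The examples on $S^n$ in \cite{IM} have non-empty Fatou set.

3. The conjecture of Martin and Mayer remains open on rational homology spheres. There we prove the Latt\`es property only under condition (3) of Theorem C.

4. We do not bound the total number of periodic points, and we do not claim that the fixed points of $f^k$ outside $Q_k$ are negligible.

\section{Preliminaries}

\subsection{Basic properties of quasiregular maps}

We use the following classical facts; see \cite[Chapters I--III and VI]{Ri}.

\begin{itemize}
\item[(Q1)] Let $g$ be non-constant and quasiregular. It is differentiable almost everywhere, images and preimages of null sets are null, and the change of variables formula holds. The local index is upper semicontinuous and multiplicative under composition. The set $\Br(g)$ is closed and null, and its complement in the domain is connected. The inverse of a $K$-quasiregular homeomorphism is $K^{n-1}$-quasiregular.

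\item[(Q2)] A uniformly bounded family of $K$-quasiregular maps from a domain of $\R^n$ into $\R^n$ is locally equicontinuous. Its locally uniform limits are $K$-quasiregular, possibly constant.

\item[(Q3)] Let quasiregular maps $g_j$ converge locally uniformly to a non-constant quasiregular map $g$, and let $v$ be a point of the domain. For every small ball $\Omega$ centred at $v$ there is a ball $B$ centred at $g(v)$ with the following property. For $g$, and for $g_j$ with $j$ large, no point of $\partial\Omega$ is mapped into $B$, and each point of $B$ has exactly $i(v,g)$ preimages in $\Omega$, counted with local index.

\item[(Q4)] If $n\ge3$, a non-constant $1$-quasiregular map of a domain of $\R^n$ into $\R^n$ is the restriction of an orientation preserving M\"obius transformation.
\end{itemize}

Property (Q3) is the stability of the topological degree, and (Q4) is the Gehring--Reshetnyak form of Liouville's theorem.

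Identify each $T_xM$ with $\R^n$ by an orientation preserving isometry. Fix $r_*>0$ such that for every $x\in M$ the map $\exp_x$ is $2$-bi-Lipschitz on the ball of radius $4r_*$, and $\mu(B(x,4r_*))<1$. This is possible since $\mu$ has no atoms. Fix $K_1$ such that, in these charts, all iterates of $f$ and their inverse branches are $K_1$-quasiregular. Let $\B$ be the open unit ball of $\R^n$.

\begin{lemm}\label{doubling}
For every $\eta>0$ there are $\sigma\in(0,1)$ and $D\ge1$ with the following property. Let $g:\B\to\B$ be $K_1$-quasiregular, with
$$
g(0)=0\quad\text{and}\quad\max_{|v|\le1/2}|g(v)|\ge\eta .
$$
Then the component $W$ of $g^{-1}(\sigma\B)$ containing $0$ has its closure in $\B$, and every point has at most $D$ preimages in $W$, counted with local index. In particular $i(0,g)\le D$.
\end{lemm}

\begin{proof}
Otherwise, for each $j\ge 2$ some $g_j$ violates the conclusion with $\sigma=1/j$ and $D=j$. By (Q2), a subsequence converges to a quasiregular map $g$ with $g(0)=0$ and $\max_{|v|\le1/2}|g(v)|\ge\eta$. So $g$ is not constant. Apply (Q3) at $v=0$. For large $j$ the component for $g_j$ lies in $\Omega$, and each point has at most $i(0,g)$ preimages in it. This is a contradiction.
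\end{proof}

\subsection{Pull-backs and backward shrinking}

Let $B\subset M$ be open and connected. A \emph{pull-back} of $B$ by $f^k$ is a component $W$ of $f^{-k}(B)$. The map $f^k:W\to B$ is proper and onto. Counted with local index, all points of $B$ have the same number of preimages in $W$. This number is the \emph{degree} of $W$, and degrees multiply under composition. A pull-back of degree one is \emph{univalent}. In that case $f^k:W\to B$ is a homeomorphism and $\sL^k1_W=d^{-k}1_B$, so
\begin{equation}\label{e:mass}
\mu(W)=d^{-k}\mu(B).
\end{equation}
For fixed $z$ and $k$, the pull-back of $B(f^k(z),r)$ containing $z$ shrinks to $z$ as $r\to0$. For small $r$ its degree is $i(z,f^k)$. The relation $z\in W_k(\hx,r)$ is open in $(\hx,z)$, so the sets defined below by means of pull-backs are Borel.

\begin{lemm}\label{expansion}
Let $U$ be an open set that meets $J$. For all large $k$, the set $f^k(U)$ is not contained in any ball of radius $r_*$.
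\end{lemm}

\begin{proof}
Otherwise there is $z$ such that $f^k(U)\subset B:=B(z,2r_*)$ for infinitely many $k$. But mixing gives $\mu(U\setminus f^{-k}(B))\to\mu(U)(1-\mu(B))>0$.
\end{proof}

\begin{lemm}\label{shrinking}
Let $B$ be a ball of radius at most $r_*$ centred at $b\in J$. Let $\phi_j:B\to M$ be continuous inverse branches of $f^{k_j}$, with $k_j\to\infty$. Suppose that each $\phi_j(B)$ lies in some ball of radius $r_*$. Then $\diam\phi_j(B')\to0$ for every compact $B'\subset B$.
\end{lemm}

\begin{proof}
Suppose not. Pass to a subsequence for which the diameters are bounded below and all the images lie in one chart. By (Q2) we may assume that $\phi_j$ converges to a non-constant quasiregular map $\phi$. We have $\phi(b)\in J$, because $J$ is closed and completely invariant. By (Q3), a fixed ball $U$ centred at $\phi(b)$ lies in $\phi_j(B)$ for large $j$. Then $f^{k_j}(U)\subset B$, contrary to Lemma~\ref{expansion}.
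\end{proof}

\subsection{Entropy}

The \emph{Bowen ball} of order $k$ and radius $r$ at $x$ is
$$
B_k(x,r):=\{y:\dist(f^j(x),f^j(y))<r\text{ for }0\le j\le k\}.
$$
For an ergodic measure $\nu$ and $\gamma\in(0,1)$, let $N_k(\nu,r,\gamma)$ be the least number of such balls whose union has measure at least $\gamma$. We use one inequality of Katok's entropy formula \cite[Theorem 1.1]{Ka}, which holds for every continuous map of a compact metric space:
\begin{equation}\label{e:Katok}
h_\nu(f)\le\lim_{r\to0}\liminf_{k\to\infty}\frac1k\log N_k(\nu,r,\gamma).
\end{equation}

\section{Good times and regular backward orbits}\label{s:good}

\subsection{Good times}

Fix $r\in(0,r_*)$ and put
$$
\rho_k(x):=\dist\bigl(x,M\setminus B_k(x,r)\bigr).
$$
Thus $B(x,\rho_k(x))$ is the largest ball centred at $x$ inside the Bowen ball. The function $\rho_k$ is positive and lower semicontinuous, $\rho_0=r$, and $\rho_{k+1}\le\rho_k$. The map
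\begin{equation}\label{e:rescale}
g_{x,k}(v):=\frac1r\exp_{f^k(x)}^{-1}\Bigl(f^k\bigl(\exp_x(\rho_k(x)v)\bigr)\Bigr)
\end{equation}
is $K_1$-quasiregular, sends $\B$ into $\B$, and fixes $0$.

\begin{defi}
Let $N\ge1$. An integer $k\ge0$ is a \emph{good time} for $x$, with respect to $r$ and $N$, if $\rho_{k+N}(x)<\rho_k(x)/2$. Otherwise it is \emph{bad}. Denote by $X_k$ the set of points for which $k$ is good.
\end{defi}

\begin{lemm}\label{good}
Given $r$ and $N$, there are $\eta>0$, $s\in(0,r)$ and $D\ge1$ such that the following holds for all $k$ and all $x\in X_k$.
\begin{enumerate}
\item $\max_{|v|\le1/2}|g_{x,k}(v)|\ge\eta$.
\item The pull-back of $B(f^k(x),s)$ by $f^k$ containing $x$ lies in $B_k(x,r)$ and has degree at most $D$.
\end{enumerate}
\end{lemm}

\begin{proof}
Choose $\eta$ so that two points at distance less than $\eta r$ stay at distance less than $r$ during $N$ iterates. If $x\in X_k$, there is $y\notin B_{k+N}(x,r)$ with $\dist(x,y)<\rho_k(x)/2$. Since $y\in B_k(x,r)$, the two orbits separate at a time in $(k,k+N]$. Hence $\dist(f^k(x),f^k(y))\ge\eta r$, which is (1).

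Now apply Lemma~\ref{doubling} to $g_{x,k}$ and put $s=\sigma r$. The component $W$ given there has its closure in $\B$. So its image under $v\mapsto\exp_x(\rho_k(x)v)$ is the whole pull-back in (2), and it lies in $B(x,\rho_k(x))$.
\end{proof}

The next lemma replaces the count of bad pull-backs in \cite{PRL}. Its proof is given in Section~\ref{s:key}.

\begin{lemm}[Key Lemma]\label{key}
For every $r\in(0,r_*)$ and $\e>0$ there are $N\ge1$ and $\theta>0$ with the following property. For all large $k$, the set
$$
Y_k:=\{x\in M:\ x\text{ has fewer than }\theta k\text{ good times in }[0,k)\}
$$
can be covered by $e^{\e k}$ Bowen balls of order $k$ and radius $r$.
\end{lemm}

\begin{coro}\label{frequent}
Let $\nu$ be ergodic with $h_\nu(f)>0$. There are $r$, $N$ and $\tau>0$ such that $\nu(X_k)\ge\tau$ for infinitely many $k$. The set $X_\infty$ of points with infinitely many good times has $\nu(X_\infty)\ge\tau$. Every $x\in X_\infty$ lies in $J$ and satisfies $\rho_k(x)\to0$.
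\end{coro}

\begin{proof}
By \eqref{e:Katok} there are $r$ and $\e>0$ such that $N_k(\nu,r,1/2)>e^{\e k}$ for all large $k$. Take $N$ and $\theta$ from the Key Lemma. Then $\nu(Y_k)<1/2$ for large $k$, so
$$
\sum_{j<k}\nu(X_j)\ge\theta k/2 .
$$
This gives the first assertion with $\tau=\theta/4$, and the second follows. If $x\in X_\infty$, the non-increasing sequence $\rho_k(x)$ halves infinitely often, so it tends to $0$. Thus the iterates are not equicontinuous at $x$, and $x\in J$.
\end{proof}

\subsection{Proof of Theorem D}

Take $r,N,\tau$ from Corollary~\ref{frequent} and $s,D$ from Lemma~\ref{good}. Since $\nu(J)\ge\tau$ and $J$ is invariant, $\nu(J)=1$.

\partn{1. Bounded degree}
Let $\hZ$ be the set of backward orbits in $J$ such that $x_{-k}\in X_k$ for infinitely many $k$. Since $\hnu\{\hx:x_{-k}\in X_k\}=\nu(X_k)$, we have $\hnu(\hZ)\ge\tau$.

Let $\hx\in\hZ$. For $j\le k$ the map $f^{k-j}$ sends $W_k(\hx,s)$ onto $W_j(\hx,s)$. Apply Lemma~\ref{good}(2) at $x_{-k}$ for arbitrarily large $k$. We get, for \emph{every} $j$,
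\begin{equation}\label{e:bounded}
W_j(\hx,s)\subset B(x_{-j},r),\qquad\deg\bigl(f^j|_{W_j(\hx,s)}\bigr)\le D .
\end{equation}
Degrees multiply, so there is $j_0=j_0(\hx)$ such that $f$ is injective on $W_j(\hx,s)$ for all $j>j_0$.

\partn{2. The branch set}
In particular, a backward orbit in $\hZ$ visits $\Br(f)$ only finitely many times. If $\nu(\Br(f))$ were positive, then by ergodicity almost every backward orbit would visit it infinitely often. Hence $\nu(\Br(f))=0$.

\partn{3. Univalence and shrinking}
Let $\hx\in\hZ$ avoid $\Br(f)$, as almost every point of $\hZ$ does. Then $i(x_{-j_0},f^{j_0})=1$, so $W_{j_0}(\hx,s')$ is univalent for some $s'\in(0,s)$. By Part 1, all the pull-backs $W_j(\hx,s')$ are univalent. By \eqref{e:bounded} and Lemma~\ref{shrinking}, $\diam W_j(\hx,s'/2)\to0$. So $\hx$ is regular.

Thus the regular backward orbits have positive measure. If $\hx$ is regular and $x_0\notin\Br(f)$, then $\hf(\hx)$ is regular. By ergodicity the regular backward orbits have full measure. \qed

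\section{The measure of maximal entropy. Proof of Theorem A}

\subsection{The entropy of $\mu$}

Let $\sB$ be the Borel $\sigma$-algebra. Each fibre of $f$ has at most $d$ points, so there is a finite Borel partition $\xi$ of $M$ such that $f$ is injective on each atom.

We have $\sL(\varphi\cdot\psi\circ f)=\psi\,\sL\varphi$, and $\mu$ is balanced. So the conditional expectation of $\varphi$ with respect to $f^{-1}\sB$ is $(\sL\varphi)\circ f$. For $x$ in an atom $A$ of $\xi$ we have $\sL1_A(f(x))=i(x,f)/d$. Therefore, as in \cite{KOPS},
\begin{equation}\label{e:lower}
h_\mu(f)\ge H_\mu(\xi\mid f^{-1}\sB)=\int\log\frac{d}{i(x,f)}\,d\mu(x).
\end{equation}

\begin{lemm}\label{positive}
$h_\mu(f)>0$.
\end{lemm}

\begin{proof}
Otherwise \eqref{e:lower} gives $i(x,f)=d$ for $\mu$-almost every $x$. The set where $i(x,f)=d$ is closed, so it contains $J$. Thus $i(x,f^k)=d^k$ for all $x\in J$ and all $k$.

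Let $D$ be given by Lemma~\ref{doubling} for $\eta=1/4$, and fix $k$ with $d^k>D$. Put
$$
m_x(t):=\max\{\dist(f^k(x),f^k(y)):\dist(x,y)\le t\},
$$
and choose $t_0\in(0,r_*)$ such that $m_x(t_0)<r_*$ for all $x$. For $x\in J$ and $t\le t_0$, the map
$$
v\mapsto m_x(t)^{-1}\exp_{f^k(x)}^{-1}\bigl(f^k(\exp_x(tv))\bigr)
$$
is open, so it sends $\B$ into $\B$. Its local index at $0$ exceeds $D$. By Lemma~\ref{doubling}, $m_x(t/2)<m_x(t)/4$. Hence $m_x(2^{-l}t_0)\le4^{-l}r_*$ for all $l$ and all $x\in J$.

For large $l$ the number $t=2^{-l}t_0$ therefore satisfies $f^k(B(x,t))\subset B(f^k(x),t)$ for every $x\in J$. Iterating this inclusion contradicts Lemma~\ref{expansion}.
\end{proof}

Now Theorem D applies to $\mu$ and gives $\mu(\Br(f))=0$. By \eqref{e:lower},
\begin{equation}\label{e:logd}
h_\mu(f)\ge\log d .
\end{equation}

\subsection{The upper bound}

The next inequality is modelled on Ledrappier's variational principle for $g$-measures \cite{L1}. Theorem D takes the place of a generating partition.

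\begin{prop}\label{upper}
Let $q:M\to(0,\infty)$ be continuous with $\sL q=1/d$. For every ergodic $\nu$ with $h_\nu(f)>0$,
$$
h_\nu(f)\le-\int\log q\,d\nu .
$$
\end{prop}

\begin{proof}
Put $I=\int\log q\,d\nu$. By Theorem D and the theorems of Birkhoff and Egorov, there are $s>0$, a point $a\in M$, a sequence $\delta_j\to0$ and a compact set $\hE\subset\widehat M$ of positive measure with the following properties:
\begin{itemize}
\item each $\hx\in\hE$ is $s$-regular, and $a\in B(x_0,s)$;
\item $\diam W_j(\hx,s)\le\delta_j$ for all $\hx\in\hE$ and all $j$;
\item $\frac1k\sum_{j=1}^k\log q(x_{-j})\to I$ uniformly on $\hE$.
\end{itemize}
The set $E_k=\{x_{-k}:\hx\in\hE\}$ has $\nu(E_k)\ge\hnu(\hE)$.

To $x_{-k}\in E_k$ associate the point $z$ of $W_k(\hx,s)$ with $f^k(z)=a$. Then
\begin{equation}\label{e:shadow}
\dist(f^j(z),f^j(x_{-k}))\le\delta_{k-j}\quad\text{for }0\le j\le k .
\end{equation}
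Since $\log q$ is uniformly continuous, $\prod_{j<k}q(f^j(z))=e^{kI+o(k)}$, uniformly on $\hE$. On the other hand, $\sL q=1/d$ gives by induction
$$
\sum_{z\in f^{-k}(a)}i(z,f^k)\prod_{j<k}q(f^j(z))=1 .
$$
So at most $e^{-kI+o(k)}$ different points $z$ occur.

Let $r>0$. Choose $l$ such that $\delta_j<r/2$ for $j\ge l$. Choose a finite partition $\zeta$ of $M$ such that $\diam f^j(A)<r$ for all $A\in\zeta$ and $0\le j\le l$. Suppose that two points of $E_k$ have the same $z$, and that their images under $f^{k-l}$ lie in the same atom of $\zeta$. By \eqref{e:shadow}, each lies in the Bowen ball of order $k$ and radius $r$ of the other. Hence $E_k$ is covered by $\#\zeta\cdot e^{-kI+o(k)}$ such balls. Now apply \eqref{e:Katok} with $\gamma=\hnu(\hE)/2$.
\end{proof}

Taking $q=1/d$ and using the variational principle, we recover the bound $\htop(f)\le\log d$ of \cite{KOPS}. With \eqref{e:logd}, this proves part 1 of Theorem A.

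\subsection{Uniqueness}

Let $\nu$ have entropy $\log d$. Almost all its ergodic components have the same entropy, so we may assume that $\nu$ is ergodic.

\partn{1. The measure $\nu$ is balanced}
Otherwise there is a continuous $\varphi$ such that $\psi:=\varphi-(\sL\varphi)\circ f$ has $\int\psi\,d\nu>0$. Note that $\sL\psi=0$. For small $t>0$ the function $q=(1+t\psi)/d$ is positive and satisfies $\sL q=1/d$. Proposition~\ref{upper} gives
$$
h_\nu(f)\le\log d-t\int\psi\,d\nu+O(t^2)<\log d ,
$$
a contradiction.

\partn{2. The measure $\nu$ equals $\mu$}
Let $\varphi$ be $1$-Lipschitz with $|\varphi|\le1$, and let $\e>0$. By Theorem D there is $s>0$ such that the $s$-regular backward orbits have $\hnu$-measure greater than $1-\e$. Let $Z_k$ be the set of $z$ such that the pull-back of $B(f^k(z),s)$ by $f^k$ containing $z$ is univalent and has diameter less than $\e$. Then $\nu(Z_k)>1-\e$ for all large $k$.

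Choose a Borel map $y\mapsto a(y)\in B(y,s)$ that takes finitely many values, all satisfying \eqref{e:equi}. The preimages of $y$ in $Z_k$ lie in different univalent pull-backs of $B(y,s)$, and each of these contains exactly one preimage of $a(y)$. Pairing these preimages, we get
$$
\bigl|\sL^k\varphi(y)-\sL^k\varphi(a(y))\bigr|\le\e+2\bigl(1-\sL^k1_{Z_k}(y)\bigr).
$$
Integrate with respect to the balanced measure $\nu$ and let $k\to\infty$. This gives $\left|\int\varphi\,d\nu-\int\varphi\,d\mu\right|\le3\e$. Hence $\nu=\mu$, and Theorem A is proved. \qed

\section{Periodic orbits. Proof of Theorem B}

\begin{lemm}\label{closing}
Let $B$ be a ball of radius at most $r_*$ centred in $J$. Let $W$ be a univalent pull-back of $B$ by $f^k$ with $\overline W\subset B$. Then $W$ contains a repelling fixed point of $f^k$.
\end{lemm}

\begin{proof}
Let $\phi:B\to W$ be the inverse branch, and let $B'\subset B$ be a closed concentric ball containing $\overline W$. By Brouwer's theorem, $\phi$ has a fixed point $p\in B'$. By Lemma~\ref{shrinking}, $\diam\phi^m(B')\to0$. So $\phi^m\to p$ uniformly on $B$.
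\end{proof}

\begin{proof}[Proof of Theorem B]
We count returning pull-backs by means of mixing, as Briend and Duval do in \cite{BD}. Fix a small $\e>0$. By Theorems A and D there is $s\in(0,r_*)$ such that the set $\hE$ of $s$-regular backward orbits has $\hmu(\hE)>1-\e$.

By the Besicovitch--Vitali covering theorem there are finitely many disjoint open balls $B_1,\dots,B_l$, centred in $J$ and of radii less than $\min\{s/2,\e\}$, with $\sum_i\mu(B_i)>1-\e$. Choose closed balls $B_i'\subset B_i$ with $\mu(B'_i)\ge(1-\e)\mu(B_i)$. Put
$$
\hE_i:=\{\hx\in\hE:x_0\in B_i\},\qquad c_i:=\hmu(\hE_i).
$$
Then $c_i\le\mu(B_i)$ and $\sum_ic_i>1-2\e$.

Let $\hE_{i,k}$ be the set of $\hx\in\hE_i$ such that
$$
x_{-k}\in B'_i\quad\text{and}\quad\diam W_k(\hx,s)<\dist(B'_i,M\setminus B_i).
$$
The second condition holds for each $\hx\in\hE_i$ when $k$ is large. Since $\hmu$ is mixing, $\hmu(\hE_{i,k})\to c_i\,\mu(B_i')$.

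For $\hx\in\hE_{i,k}$ we have $B_i\subset B(x_0,s)$. So the pull-back of $B_i$ by $f^k$ containing $x_{-k}$ is univalent and has its closure in $B_i$. Let $n_{i,k}$ be the number of these pull-backs. Their union has $\mu$-measure at least $\hmu(\hE_{i,k})$. By \eqref{e:mass},
$$
\liminf_{k\to\infty}d^{-k}n_{i,k}\ge c_i\,\frac{\mu(B_i')}{\mu(B_i)}\ge(1-\e)c_i .
$$
The pull-backs are disjoint, and by Lemma~\ref{closing} each contains a repelling fixed point of $f^k$. So for large $k$ we can choose exactly $\lfloor(1-2\e)c_id^k\rfloor$ such points in each $B_i$.

Let $\mu_k$ be $d^{-k}$ times the counting measure on the chosen points. Then $\mu_k(B_i)\le\mu(B_i)$ for each $i$, and $\mu_k(M)\ge1-5\e$ for large $k$. Since $\diam B_i\le2\e$, every $1$-Lipschitz $\varphi$ with $|\varphi|\le1$ satisfies
$$
\Bigl|\int\varphi\,d\mu_k-\int\varphi\,d\mu\Bigr|\le7\e .
$$
Letting $\e$ tend to $0$ slowly with $k$, we obtain the sets $Q_k$. The last assertion follows because the support of $\mu$ is $J$.
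\end{proof}

\section{Rigidity. Proof of Theorem C}

In this section $n\ge3$. The implication (2)$\Rightarrow$(3) follows from Theorem A.

For (1)$\Rightarrow$(2), let $\nu$ be the image under $h$ of normalized Lebesgue measure on a fundamental domain of $\Gamma$. By (Q1) it is absolutely continuous. If $\lambda$ is the ratio of $T$, then $\nu(f(E))=\lambda^n\nu(E)$ for every Borel set $E$ on which $f$ is injective. Almost every point has $d$ distinct preimages, so $\lambda^n=d$ and $\nu$ is balanced. By \eqref{e:equi}, $\int\varphi\,d\nu=\int\sL^k\varphi\,d\nu\to\int\varphi\,d\mu$ for continuous $\varphi$. Hence $\nu=\mu$.

It remains to prove (3)$\Rightarrow$(1). We blow up at a Lebesgue point of an invariant conformal structure. This idea goes back to Sullivan and Tukia \cite{Tu}, and was applied to uniformly quasiregular maps of spheres in \cite{MM}. The new input is that a suitable point exists, by Corollary~\ref{frequent}. We give the whole argument, since $M$ is arbitrary.

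\subsection{Flat maps}

By a theorem of Iwaniec and Martin \cite{IM}, see \cite{OP} for manifolds, there is a measurable Riemannian metric $G$ on $M$, uniformly equivalent to the given one, such that $f^*G$ is a multiple of $G$ at almost every point.

\begin{defi}
A non-constant quasiregular map $h$ from a domain of $\R^n$ to $M$ is \emph{flat} if $h^*G$ is a multiple of the Euclidean metric at almost every point.
\end{defi}

If $h$ is flat, so are $f\circ h$ and $h\circ\gamma$ for every orientation preserving M\"obius transformation $\gamma$.

\begin{lemm}\label{flat}
Let $h_1$ and $h_2$ be flat.
\begin{enumerate}
\item If $h_1(v)=h_2(w)$ and $w\notin\Br(h_2)$, then $h_1=h_2\circ\gamma$ near $v$, for an orientation preserving M\"obius transformation $\gamma$ with $\gamma(v)=w$.
\item If $h_1$ and $h_2$ have the same domain $\Omega$ and agree on a non-empty open set, then they are equal.
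\end{enumerate}
\end{lemm}

\begin{proof}
Near $v$ the map $h_2^{-1}\circ h_1$ is $1$-quasiregular, so (1) follows from (Q4).

For (2), let $\Omega'$ be the interior of the set where $h_1=h_2$. Let $v\notin\Br(h_2)$ be a limit point of $\Omega'$ in $\Omega$. Then $h_1(v)=h_2(v)$. The transformation $\gamma$ given by (1) for $w=v$ is the identity on an open set, hence everywhere. So $v\in\Omega'$. Since $\Omega\setminus\Br(h_2)$ is connected and dense, $h_1=h_2$.
\end{proof}

\begin{lemm}\label{chart}
Under condition (3) of Theorem C, we have $J=M$ and there is an injective flat map.
\end{lemm}

\begin{proof}
Let $\nu$ be the measure in (3). If a null Borel set $Z$ had $\nu(Z)>0$, then $\bigcup_kf^{-k}(Z)$ would be a null set of full $\nu$-measure. So $\nu$ is absolutely continuous. Hence the set $X_\infty\subset J$ of Corollary~\ref{frequent} has positive volume. Choose $x\in X_\infty$ that is a density point of $J$ and a Lebesgue point of $G$.

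Let $k_j$ be good times for $x$, and put $t_j=\rho_{k_j}(x)$, so that $t_j\to0$. By (Q2) and Lemma~\ref{good}(1), we may assume that the maps
$$
g_j(v):=f^{k_j}(\exp_x(t_jv)),\qquad v\in\B,
$$
converge locally uniformly to a non-constant quasiregular map $g:\B\to M$.

Since $x$ is a density point of $J$, each $v\in\B$ is a limit of points $v_j$ with $\exp_x(t_jv_j)\in J$. Hence $g(\B)\subset J$, and $J$ has interior points. The interior of $J$ has positive $\mu$-measure. By \eqref{e:equi}, almost every point of $M$ has an iterated preimage in it, and so belongs to $J$. Thus $J=M$.

The metric $g_j^*G$ is a pointwise multiple of the metric $G_j$ whose matrix at $v$ is the matrix of $\exp_x^*G$ at $t_jv$. By the choice of $x$, the $G_j$ converge in measure to a constant metric. After an orientation preserving linear change of the variable $v$, this limit is the Euclidean metric.

Apply (Q3) at a point outside $\Br(g)$. We obtain balls $\Omega$ and $B$ such that $g$ and, for large $j$, $g_j$ have unique inverse branches $\phi,\phi_j:B\to\Omega$. By (Q2) and uniqueness, $\phi_j\to\phi$ locally uniformly. Each $\phi_j^*G_j$ is a pointwise multiple of $G$. By Lemma~\ref{limit} in the Appendix, the restriction of $g$ to $\phi(B)$ is flat.
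\end{proof}

\subsection{From a flat chart to a Latt\`es map}

\

\partn{1. An entire flat map}
Let $h_0$ be injective and flat. By Theorem B, and since $J=M$, the image of $h_0$ contains a repelling fixed point $p$ of some $f^k$. By Lemma~\ref{flat}(1), near $h_0^{-1}(p)$ we have $f^k\circ h_0=h_0\circ A$ for a M\"obius transformation $A$. The iterates of $A^{-1}$ contract a neighbourhood of this fixed point uniformly onto it, so $A$ is loxodromic. After composing $h_0$ with a M\"obius transformation, we may assume that $h_0(0)=p$ and that $A$ is a linear similarity of ratio greater than $1$.

For $v\in\R^n$ and large $m$ put
$$
h(v):=f^{km}\bigl(h_0(A^{-m}v)\bigr).
$$
This does not depend on $m$, and it defines a flat map $h:\R^n\to M$ with $f^k\circ h=h\circ A$. By \eqref{e:equi}, the image of $h$ has full volume.

The map $h$ has no limit at $\infty$. Indeed, let $\Omega$ be a ball whose closure omits $0$. If the limit existed, the sets $f^{km}(h(\Omega))=h(A^m\Omega)$ would shrink to a point, contrary to Lemma~\ref{expansion}.

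\partn{2. Lifting}
\emph{Let $h_1:\R^n\to M$ be flat, and suppose that $h_1(v)=h(w)$ with $w\notin\Br(h)$. Then $h_1=h\circ\gamma$ for an orientation preserving similarity $\gamma$ with $\gamma(v)=w$.}

Indeed, Lemma~\ref{flat} gives a M\"obius transformation $\gamma$ with $\gamma(v)=w$ and $h_1=h\circ\gamma$ on $\R^n\setminus\{\gamma^{-1}(\infty)\}$. If $\gamma^{-1}(\infty)$ were finite, $h$ would tend to $h_1(\gamma^{-1}(\infty))$ at $\infty$. So $\gamma$ fixes $\infty$.

\partn{3. The group}
Let $\Gamma$ be the group of orientation preserving similarities $\gamma$ with $h\circ\gamma=h$. If some $\gamma\in\Gamma$ were not an isometry, all orbits of $\gamma$ or of $\gamma^{-1}$ would converge to one point, and $h$ would be constant. So $\Gamma$ consists of isometries. It is discrete, because $h$ is injective on some ball.

The fibres of $h$ are the orbits of $\Gamma$. To see this, let $h(v)=h(w)$. Since $h$ is open and $h(\Br(h))$ is null, there are $v_j\to v$ and $w_j\to w$ with $h(v_j)=h(w_j)\notin h(\Br(h))$. By Part 2, $w_j=\gamma_j(v_j)$ for some $\gamma_j\in\Gamma$. By discreteness a subsequence of $\gamma_j$ is constant, so $w\in\Gamma v$.

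\partn{4. The similarity}
The map $f\circ h$ is flat. Its image is open, so it meets the set $h(\R^n)\setminus h(\Br(h))$, which has full volume. By Part 2, $f\circ h=h\circ T$ for a similarity $T$. Then $h\circ T^k=h\circ A$, so $T^kA^{-1}\in\Gamma$. Hence $T$ has ratio $\lambda>1$. Move the origin to the fixed point of $T$, so that $T$ is linear. For $\gamma\in\Gamma$ we have
$$
h\circ T\circ\gamma=f\circ h\circ\gamma=f\circ h=h\circ T .
$$
Therefore $T\Gamma T^{-1}\subset\Gamma$.

\partn{5. Cocompactness}
By Bieberbach's theorem for discrete groups \cite[Section 5.4]{Ra}, $\Gamma$ preserves an affine subspace on which it acts cocompactly. Let $E$ be the parallel linear subspace. Every orbit of $\Gamma$ is at finite Hausdorff distance from $E$. Since $T(\Gamma0)\subset\Gamma0$, the subspace $T(E)$ stays at bounded distance from $E$. So $T(E)=E$, and
\begin{equation}\label{e:escape}
\dist(T^mv,E)=\lambda^m\dist(v,E).
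\end{equation}

Suppose that $h(v)$ is recurrent for $f$. Then $h(T^mv)$ lies in the open set $h(B(v,1))$ for infinitely many $m$. For these $m$ we have $T^mv\in\Gamma B(v,1)$, so $\dist(T^mv,E)$ is bounded along them. By \eqref{e:escape}, $v\in E$.

Recurrent points are dense in $M$, because $\mu$ has full support. As $h$ is open, their preimages are dense in $\R^n$. Thus $E=\R^n$ and $\Gamma$ is cocompact. The image of $h$ is now compact and open, so it is $M$. Hence $f$ is a Latt\`es map, and $h$ induces a homeomorphism from $\R^n/\Gamma$ onto $M$. This proves Theorem C. Together with Lemma~\ref{chart} and \cite{K1}, it also proves Corollary~\ref{c:lattes}. \qed

\section{Proof of the Key Lemma. Counting bad orbits}\label{s:key}

The proof uses only (Q2) and the definitions of Section~\ref{s:good}. Its last part is a volume estimate of the kind behind Ruelle's inequality \cite{Ru}.

\partn{Part 1}
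\emph{There is $C_0>0$, depending only on $f$ and $r$, such that}
\begin{equation}\label{e:drop}
\rho_{j+1}(x)\ge e^{-C_0}\rho_j(x)\quad\text{for all }x\in M\text{ and }j\ge0 .
\end{equation}

Choose $r_1>0$ such that $\dist(y,z)<r_1$ implies $\dist(f(y),f(z))<r$. By (Q2), the maps $g_{x,j}$ of \eqref{e:rescale} are equicontinuous at $0$. So there is $C_0>0$ such that $|g_{x,j}(v)|<r_1/r$ for all $x$, all $j$ and all $|v|<e^{-C_0}$. The ball $B(x,e^{-C_0}\rho_j(x))$ then lies in $B_j(x,r)$, and $f^j$ maps it into $B(f^j(x),r_1)$. Hence it lies in $B_{j+1}(x,r)$, which proves \eqref{e:drop}.

\partn{Part 2}
Choose $N$ and $\theta$ such that
$$
\beta:=C_0\theta+\frac{\log2}N<\frac\e n .
$$
Let $x\in Y_k$. Starting at time $0$, move forward as follows until a time at least $k$ is reached. From a good time $j$ go to $j+1$. From a bad time $j$ go to $j+N$.

There are fewer than $\theta k$ moves of the first kind. By \eqref{e:drop}, each of them divides $\rho_j(x)$ by at most $e^{C_0}$. There are at most $k/N+1$ moves of the second kind. By the definition of a bad time, each of them divides $\rho_j(x)$ by at most $2$. Since $\rho_0(x)=r$ and $\rho_j(x)$ is non-increasing in $j$,
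$$
\rho_k(x)\ge\rho:=\frac r2\,e^{-\beta k}\quad\text{for all }x\in Y_k .
$$

\partn{Part 3}
Take a maximal subset of $Y_k$ whose points are at mutual distance at least $\rho$. By comparison of volumes it has at most $C\rho^{-n}$ points, where $C$ depends only on $M$. The balls of radius $\rho$ centred at these points cover $Y_k$. By Part 2, each of them lies in a Bowen ball of order $k$ and radius $r$. Since $n\beta<\e$, we have $C\rho^{-n}\le e^{\e k}$ for large $k$. \qed

\appendix
\section{Limits of almost conformal maps}

The following fact is of a standard kind, compare \cite{Tu} and \cite{MM}. We prove it in the form used in Lemma~\ref{chart}.

\begin{lemm}\label{limit}
Let $B\subset M$ be a ball and $\Omega\subset\R^n$ a bounded domain. Let $\phi_j:B\to\Omega$ be injective quasiregular maps converging locally uniformly to an injective quasiregular map $\phi$. Let $G_j$ be measurable metrics on $\Omega$ that are equivalent to the Euclidean metric with a constant independent of $j$, and that converge to it in measure. Suppose that $\phi_j^*G_j$ is a multiple of $G$ at almost every point. Then the pull-back of the Euclidean metric by $\phi$ is a multiple of $G$ at almost every point.
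\end{lemm}

\begin{proof}
For a quasiregular map $\psi:B\to\R^n$, compute the Hilbert--Schmidt norm $|D\psi|$ and the Jacobian $\Jac\psi$ with respect to $G$ and the Euclidean metric. Put $e(\psi)=(|D\psi|^2/n)^{n/2}$. By the inequality of arithmetic and geometric means, $e(\psi)\ge\Jac\psi$, with equality exactly where $D\psi$ is conformal or zero.

The hypothesis on $\phi_j$ gives
$$
e(\phi_j)=(\kappa_j\circ\phi_j)\Jac\phi_j,\qquad\text{where }\kappa_j=\Bigl(\tfrac1n\tr G_j^{-1}\Bigr)^{n/2}(\det G_j)^{1/2}.
$$
The functions $\kappa_j$ are uniformly bounded and tend to $1$ in measure. Let $B'$ be a ball whose closure lies in $B$. By a change of variables,
$$
\int_{B'}e(\phi_j)\,d\vol_G=\int_{\phi_j(B')}\kappa_j(v)\,dv=\vol(\phi_j(B'))+o(1).
$$
In particular the $\phi_j$ are bounded in $W^{1,n}(B')$, so they converge weakly to $\phi$ in this space. The integrand $e$ is convex in the derivative, so its integral is weakly lower semicontinuous. By uniform convergence, $\limsup_j\vol(\phi_j(B'))\le\vol(\phi(\overline{B'}))$, and $\phi(\partial B')$ is null by (Q1). Therefore
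$$
\int_{B'}e(\phi)\,d\vol_G\le\vol(\phi(B'))=\int_{B'}\Jac\phi\,d\vol_G .
$$
Hence $e(\phi)=\Jac\phi$ almost everywhere.
\end{proof}

\begin{thebibliography}{KOPS}

\bibitem[AKP]{AKP} L. Astola, R. Kangaslampi, K. Peltonen, \emph{Latt\`es-type mappings on compact manifolds}, Conform. Geom. Dyn. 14 (2010).

\bibitem[Be]{Be} W. Bergweiler, \emph{Iteration of quasiregular mappings}, Comput. Methods Funct. Theory 10 (2010).

\bibitem[BD]{BD} J.-Y. Briend, J. Duval, \emph{Exposants de Liapounoff et distribution des points p\'eriodiques d'un endomorphisme de $\mathbb{CP}^k$}, Acta Math. 182 (1999).

\bibitem[FLM]{FLM} A. Freire, A. Lopes, R. Ma\~n\'e, \emph{An invariant measure for rational maps}, Bol. Soc. Brasil. Mat. 14 (1983).

\bibitem[HP]{HP} P. Ha\"{\i}ssinsky, K. M. Pilgrim, \emph{Coarse expanding conformal dynamics}, Ast\'erisque 325 (2009).

\bibitem[Hi]{Hi} A. Hinkkanen, \emph{Uniformly quasiregular semigroups in two dimensions}, Ann. Acad. Sci. Fenn. Math. 21 (1996).

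\bibitem[HMM]{HMM} A. Hinkkanen, G. J. Martin, V. Mayer, \emph{Local dynamics of uniformly quasiregular mappings}, Math. Scand. 95 (2004).

\bibitem[IM]{IM} T. Iwaniec, G. J. Martin, \emph{Quasiregular semigroups}, Ann. Acad. Sci. Fenn. Math. 21 (1996).

\bibitem[K]{K1} I. Kangasniemi, \emph{Sharp cohomological bound for uniformly quasiregularly elliptic manifolds}, Amer. J. Math. 143 (2021).

\bibitem[KOPS]{KOPS} I. Kangasniemi, Y. Okuyama, P. Pankka, T. Sahlsten, \emph{Entropy in uniformly quasiregular dynamics}, Ergodic Theory Dynam. Systems 41 (2021).

\bibitem[Ka]{Ka} A. Katok, \emph{Lyapunov exponents, entropy and periodic orbits for diffeomorphisms}, Publ. Math. IH\'ES 51 (1980).

\bibitem[L1]{L1} F. Ledrappier, \emph{Principe variationnel et syst\`emes dynamiques symboliques}, Z. Wahrsch. Verw. Gebiete 30 (1974).

\bibitem[L2]{L2} F. Ledrappier, \emph{Quelques propri\'et\'es ergodiques des applications rationnelles}, C. R. Acad. Sci. Paris S\'er. I Math. 299 (1984).

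\bibitem[Ly]{Ly} M. Lyubich, \emph{Entropy properties of rational endomorphisms of the Riemann sphere}, Ergodic Theory Dynam. Systems 3 (1983).

\bibitem[Man]{Man} R. Ma\~n\'e, \emph{On the uniqueness of the maximizing measure for rational maps}, Bol. Soc. Brasil. Mat. 14 (1983).

\bibitem[MM]{MM} G. J. Martin, V. Mayer, \emph{Rigidity in holomorphic and quasiregular dynamics}, Trans. Amer. Math. Soc. 355 (2003).

\bibitem[May]{May} V. Mayer, \emph{Uniformly quasiregular mappings of Latt\`es type}, Conform. Geom. Dyn. 1 (1997).

\bibitem[OP]{OP} Y. Okuyama, P. Pankka, \emph{Equilibrium measures for uniformly quasiregular dynamics}, J. London Math. Soc. (2) 89 (2014).

\bibitem[PRL]{PRL} F. Przytycki, J. Rivera-Letelier, \emph{Geometric pressure for multimodal maps of the interval}, Mem. Amer. Math. Soc. 259 (2019); arXiv:1405.2443.

\bibitem[Ra]{Ra} J. G. Ratcliffe, \emph{Foundations of hyperbolic manifolds}, 2nd ed., Springer, 2006.

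\bibitem[Ri]{Ri} S. Rickman, \emph{Quasiregular mappings}, Springer, 1993.

\bibitem[Ru]{Ru} D. Ruelle, \emph{An inequality for the entropy of differentiable maps}, Bol. Soc. Brasil. Mat. 9 (1978).

\bibitem[Si]{Si} H. Siebert, \emph{Fixpunkte und normale Familien quasiregul\"arer Abbildungen}, Dissertation, Universit\"at Kiel, 2004.

\bibitem[Tu]{Tu} P. Tukia, \emph{On quasiconformal groups}, J. Analyse Math. 46 (1986).

\bibitem[Zd]{Zd} A. Zdunik, \emph{Parabolic orbifolds and the dimension of the maximal measure for rational maps}, Invent. Math. 99 (1990).

\end{thebibliography}

\end{document}
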